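\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\osc}{osc}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\htop}{h_{\mathrm{top}}}

\title[Equilibrium states of toral automorphisms]{On equilibrium states of quasihyperbolic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

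\begin{abstract}
We prove that for an ergodic toral automorphism with two-dimensional center every $C^{1+\eps}$ potential has exactly one equilibrium state. No smallness condition or pressure gap is assumed, and the result covers all ergodic automorphisms of $\T^d$ with $d\le5$. The equilibrium state is fully supported and Bernoulli, and its correlations decay faster than any power. The pressure is infinitely differentiable along every line of such potentials. In the opposite direction, we show that every nonhyperbolic ergodic toral automorphism has potentials with summable variations and arbitrarily many ergodic equilibrium states.
\end{abstract}
\maketitle

This paper concerns ergodic automorphisms of tori that have eigenvalues on the unit circle. These \emph{quasihyperbolic} automorphisms are the systems for which the weak specification property was devised. Kwietniak, Oprocha and Rams \cite{KOR} and, independently, Pavlov \cite{Pavlov16} showed by symbolic examples that weak specification does not force uniqueness of equilibrium states, even for the zero potential. This leaves the question of what happens for the motivating examples. There the zero potential is covered by a theorem of Berg \cite{Berg}. The published criteria for other potentials require bounded distortion of Birkhoff sums along the center, which fails for every potential with a strict local maximum at $0$.

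We answer the question for smooth potentials when the center is two-dimensional, as it is for every quasihyperbolic automorphism of $\T^4$. Every $C^{1+\eps}$ potential, however large, has a unique equilibrium state. This measure is Bernoulli and rapidly mixing, and there are no phase transitions of finite order (Theorem~\ref{thm:main}). To our knowledge, this is the first uniqueness theorem for a nonexpansive toral automorphism that holds for all potentials of a given smoothness. We also prove that phase transitions do occur, for every quasihyperbolic automorphism, in a class of potentials for which hyperbolic automorphisms have none (Theorem~\ref{thm:dini}). We do not settle the case of arbitrary H\"older or Lipschitz potentials, nor that of smooth potentials for irreducible automorphisms with a larger center (see Remark~\ref{rem:limits}).

\section{Basic definitions and notation}

A matrix $A\in GL_d(\Z)$ acts on $\T^d=\R^d/\Z^d$. We always assume that $A$ is \emph{ergodic}, that is, no eigenvalue is a root of unity. We call $A$ \emph{irreducible} if its characteristic polynomial is irreducible over $\mathbb Q$. Write $\R^d=E^s\oplus E^c\oplus E^u$ for the splitting given by the eigenvalues of modulus less than, equal to and greater than one, and write $v=v^s+v^c+v^u$ for $v\in\R^d$. We put $E^{cs}=E^c\oplus E^s$ and call $E^c$ the \emph{center}. The space $E^u$ embeds in $\T^d$. Its image is dense, because an automorphism without expanding eigenvalues has only roots of unity as eigenvalues (Kronecker's theorem).

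If $A|_{E^c}$ is diagonalizable over $\CC$, we fix an inner product and $\lambda>1$ such that the splitting is orthogonal, $A|_{E^c}$ is an isometry, and $A|_{E^s}$ and $A^{-1}|_{E^u}$ have norm at most $\lambda^{-1}$. The distance from $x\in\T^d$ to $0$ is $\|x\|$, and $dx$ is the Haar probability measure.

For a continuous \emph{potential} $\ph\colon\T^d\to\R$ let $S_n\ph=\sum_{j<n}\ph\circ A^j$. The \emph{pressure} $P(\ph)$ is the supremum of $h_\mu(A)+\int\ph\,d\mu$ over the invariant probability measures $\mu$ (see \cite{Walters}). A measure attaining it is an \emph{equilibrium state}. Equilibrium states exist, since entropy is upper semicontinuous for $C^\infty$ maps \cite{Newhouse}. If $\mu$ is one of them, then $P(\ph+\tau\psi)\ge P(\ph)+\tau\int\psi\,d\mu$ for all $\tau\in\R$. Hence
\begin{equation}\label{eq:tangent}
\int\psi\,d\mu=\frac{d}{d\tau}\Big|_{\tau=0}P(\ph+\tau\psi)
\quad\text{whenever this derivative exists.}
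\end{equation}
Suppose that $A|_{E^c}$ is an isometry and put $J=|\det A|_{E^u}|$. Bowen balls of order $n$ and of a fixed small radius have volume comparable to $J^{-n}$. Comparing the integral below with a sum over a maximal separated set gives
\begin{equation}\label{eq:pressure}
P(\ph)=\log J+\lim_{n\to\infty}\frac1n\log\int e^{S_n\ph}\,dx .
\end{equation}

For $1<\alpha\le2$ we denote by $C^\alpha$ the space of functions whose derivative is H\"older continuous with exponent $\alpha-1$. We write $\osc F=\max F-\min F$. The letters $C$ and $c$ stand for positive constants, which may change from line to line.

\section{Specification and the cost of gluing}

Bowen \cite{Bowen} proved that an expansive system with specification has a unique equilibrium state for each potential whose Birkhoff sums have bounded distortion on Bowen balls. This applies to hyperbolic automorphisms and potentials with \emph{summable variations}, meaning that $\sum_j\sup_{\|x-y\|\le2^{-j}}|\ph(x)-\ph(y)|<\infty$. Marcus \cite{Marcus} showed that all ergodic toral automorphisms have weak specification, and Dateyama \cite{Dateyama} extended this to compact abelian groups. The Haar measure of an ergodic toral automorphism is Bernoulli \cite{Katznelson} and exponentially mixing \cite{Lind}. In the quasihyperbolic case the other invariant measures are much less understood, see Lindenstrauss and Schmidt \cite{LS}.

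The closest uniqueness results are those of Climenhaga, Pesin and Zelerowicz \cite{CPZ} and of Carrasco and Rodriguez Hertz \cite{CRH}. The former assume bounded distortion along center-stable leaves. The latter treat the geometric potential and potentials that are constant on center leaves, and for an irreducible quasihyperbolic automorphism all of these are constant. The criterion of Climenhaga and Thompson \cite{CT} needs measures of large pressure to be almost expansive, and here no measure is.

The difficulty is that an irreducible quasihyperbolic automorphism has no homoclinic points other than $0$. Any gluing of two orbits leaves an error in the center direction, and this error never decays. To keep Birkhoff sums of length $n$ under control, the error must be a negative power of $n$. Specification achieves this with a gap of length $C\log n$, which changes the weight of the orbit by a large power of $n$. Pavlov \cite{Pavlov16,Pavlov19} found, for expansive systems, that losses of this size can destroy uniqueness, while losses of size $n^{o(1)}$ cannot.

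We glue in a different way. Instead of one gap we use few, sparsely placed corrections, arranged in a hierarchy. They reach precision $\delta$ at a cost of only $(\log1/\delta)^\gamma$, with $\gamma<1$. This yields a Harnack inequality for a transfer operator, and an argument in the style of Doeblin does the rest.

\section{Smooth potentials and equilibrium states}

Throughout this section we assume:
\begin{itemize}
\item[(H)] $A$ is ergodic, $A|_{E^c}$ is diagonalizable over $\CC$, and no irreducible factor of the characteristic polynomial has more than two roots on the unit circle.
\end{itemize}
This holds for ergodic $A$ with $\dim E^c\le2$, and for products of such automorphisms. It holds for all ergodic $A$ when $d\le5$, since $\dim E^c$ is even and at most $d-2$. We proceed as follows.
\begin{enumerate}
\item We solve a steering problem for one rotation of the plane.
\item We deduce that a transfer operator loses memory faster than any power.
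\item We express the pressure through this operator and prove that it is smooth.
\item We construct the equilibrium state from a Markov chain.
\end{enumerate}

\subsection{Steering a rotation}
Fix $\alpha\in(1,2]$ and an algebraic number $\omega$ with $|\omega|=1$ which is not a root of unity. By the theory of linear forms in logarithms \cite[Theorem 3.1]{Baker}, there is $B$ such that
\begin{equation}\label{eq:baker}
|\omega^n-1|\ge(2n)^{-B}\qquad\text{for all }n\ge1.
\end{equation}

\begin{lemma}\label{lem:dense}
There is $\sigma>0$ such that, for all large $Q$, any $Q$ consecutive powers of $\omega$ are $Q^{-\sigma}$-dense in the unit circle.
\end{lemma}
\begin{proof}
Given $m$, Dirichlet's theorem gives $1\le q\le m$ such that $\omega^q$ is a rotation by an angle of size at most $2\pi/m$. By \eqref{eq:baker} this size is at least $(2m)^{-B}$. So the powers $\omega^{jq}$ with $0\le j\le2\pi(2m)^B$ are $2\pi/m$-dense. Take $\sigma=1/(B+2)$.
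\end{proof}

A \emph{word} of length $T$ is a sequence of integers $w=(k_0,\dots,k_{T-1})$. For $b\in\CC$ put
\[
\val(w)=\sum_{n<T}k_n\omega^{-n},\qquad
\cost(w;b)=\sum_{n<T}\Big(|k_n|+\Big|b+\sum_{j\le n}k_j\omega^{-j}\Big|^\alpha\Big),
\]
and $\cost(w)=\cost(w;0)$. Note that
\begin{equation}\label{eq:offset}
\cost(w;b)\le2\cost(w)+2T|b|^\alpha.
\end{equation}
For $t\ge T$ let $w^{[t]}$ consist of $w$, then $t-T$ zeros, and then $-w$. This word has length $T+t$, and
\begin{equation}\label{eq:double}
\val(w^{[t]})=(1-\omega^{-t})\val(w),\qquad
\cost(w^{[t]})\le3\cost(w)+2t|\val(w)|^\alpha.
\end{equation}
Fix $\chi$ with $2<\chi<1+\alpha$, and put $\gamma=\log2/\log\chi<1$. This is the only place where we use $\alpha>1$.

\begin{lemma}\label{lem:fast}
There are words $w_j$ of lengths $T_j$ such that, with $\delta_j=|\val(w_j)|$, we have for all large $j$
\[
c\chi^j\le\log(1/\delta_j)\le C\chi^j,\qquad T_j\le\delta_j^{-\alpha},\qquad\cost(w_j)\le C2^j.
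\]
\end{lemma}
\begin{proof}
Let $m_j$ be the least positive integer with $|\omega^{m_j}-1|\le2\pi\exp(-\chi^j)$. The sequence $m_j$ is nondecreasing, and $m_j\le\exp(\chi^j)$ by Dirichlet's theorem. Put
\[
t_j=2^jm_j,\qquad w_0=(1),\qquad w_{j+1}=w_j^{[t_j]}.
\]
This is legitimate, because $T_j=1+\sum_{i<j}2^im_i\le t_j$. We have $\delta_{j+1}=\delta_j|1-\omega^{t_j}|$ and $|1-\omega^{t_j}|\le2^{j+1}\pi\exp(-\chi^j)$. Hence
\[
\log(1/\delta_j)\ge\frac{\chi^j}{\chi-1}-C(j+1)^2,
\]
while \eqref{eq:baker} gives $\log(1/\delta_j)\le C\chi^j$. Since $\alpha>\chi-1$, it follows that $t_j\delta_j^\alpha\le\exp(-c\chi^j)$ for large $j$. In particular $T_j\le\delta_j^{-\alpha}$.

The absolute values of the letters of $w_j$ add up to $2^j$. Let $N_j$ be the $\ell^\alpha$ norm of the sequence of partial sums of $\val(w_j)$. The corresponding sequence for $w_{j+1}$ is a sum of two sequences. The first consists of two disjointly supported copies of the sequence for $w_j$, one of them rotated. The second has $t_j$ nonzero entries, each of modulus $\delta_j$. By Minkowski's inequality,
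\[
N_{j+1}\le2^{1/\alpha}N_j+t_j^{1/\alpha}\delta_j .
\]
The last terms are summable, so $N_j^\alpha\le C2^j$.
\end{proof}

Next we reach every scale, using words that are much shorter.

\begin{lemma}\label{lem:scale}
For $\eta\in(0,1]$ there is $C_\eta$ such that for every small $\rho>0$ there is a word $w$ of length at most $\rho^{-\eta}$ with
\[
\rho\le|\val(w)|\le2\rho,\qquad\cost(w)\le C_\eta(\log1/\rho)^\gamma.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:fast} we can choose $j$ with $\rho^{\eta/4}\le\delta_j\le\rho^{c\eta}$. Then $\cost(w_j)\le C(\chi^j)^\gamma\le C(\log1/\rho)^\gamma$. Put $Q=\lceil1/\delta_j\rceil$ and start with $w=w_j$.

Suppose that the current word $w$ has length $T$ and $|\val(w)|>2\rho$. Put $s=\max(4Q^{-\sigma},2\rho/|\val(w)|)\le1$. By Lemma~\ref{lem:dense} there is $t\in[T,T+Q)$ with $s/2\le|1-\omega^{-t}|\le s$. Replace $w$ by $w^{[t]}$. The new value has modulus at least $\rho$. Either this modulus is at most $2\rho$, and we stop, or it has been multiplied by at most $4Q^{-\sigma}\le\rho^{c\eta}$. So we stop after a number of steps bounded in terms of $\eta$.

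All lengths that occur are therefore at most $C_\eta\delta_j^{-\alpha}\le\rho^{-\eta}$, and all values have modulus at most $\delta_j$. The bound on the cost follows from \eqref{eq:double}.
\end{proof}

\begin{proposition}\label{prop:steer}
Let $R>0$ and $\eta\in(0,1]$. There is $C$ such that for every small $\delta>0$ and every $b\in\CC$ with $|b|\le R$ there is a word $w$ of length at most $\delta^{-\eta}$ with
\[
|b+\val(w)|\le\delta,\qquad\cost(w;b)\le C(\log1/\delta)^\gamma.
\]
\end{proposition}
\begin{proof}
We build $w$ from left to right. The \emph{position} is $b$ plus the value of the part already built. Suppose that the position $b'$ satisfies $|b'|\le\rho$, with $\rho$ small. Let $w'$ be the word given by Lemma~\ref{lem:scale} for $\rho$ and $\eta/2$. Since $|b'|\le2|\val(w')|$, we can write $-b'=(a_1+a_2)\val(w')$ with $|a_1|=|a_2|=1$.

Put $Q=\lceil\rho^{-\eta/2}\rceil$. Append fewer than $Q$ zeros, so as to reach a time $t$ with $|\omega^{-t}-a_1|\le Q^{-\sigma}$, and then append $w'$. Do the same for $a_2$. The new position has modulus at most $4\rho Q^{-\sigma}\le\rho^{1+\eta\sigma/4}$. This stage has length at most $4Q$. By \eqref{eq:offset} its cost is at most
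\[
C\cost(w')+CQ\rho^\alpha\le C(\log1/\rho)^\gamma.
\]

Fix $\rho_0$ so small that the above works for all $\rho\le\rho_0$. The group $\Z[\omega^{-1}]$ is dense in $\CC$, as its closure contains the unit circle. By compactness, one of finitely many words brings any $b$ with $|b|\le R$ to within $\rho_0$ of $0$. Then run the stages for $\rho_{i+1}=\rho_i^{1+\eta\sigma/4}$ as long as $\rho_i>\delta$. The bounds for their lengths and costs grow at least geometrically. Hence the total length is at most $C\delta^{-\eta/2}$, and the total cost is at most $C(\log1/\delta)^\gamma$.
\end{proof}

\subsection{A transfer operator}
For $\theta\in(0,1]$, $\alpha\in(1,2]$ and $M\ge1$, let $\F=\F(\theta,\alpha,M)$ be the set of functions $\Phi\colon\T^d\to[-M,M]$ such that
\[
|\Phi(x+v)-\Phi(x)|\le M|v|^\theta,\qquad
|\Phi(x+e)+\Phi(x-e)-2\Phi(x)|\le M|e|^\alpha
\]
for all $x\in\T^d$, $v\in\R^d$ and $e\in E^c$. All estimates in this subsection and the next are uniform in $\Phi\in\F$. We may decrease $\theta$ at the price of doubling $M$.

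Let $\kappa$ be the probability density on $E^u$ proportional to $e^{-|\xi|}$. For continuous $g$ define
\[
Lg(x)=\int_{E^u}\kappa(\xi)\,e^{\Phi(x+\xi)}\,g\big(A(x+\xi)\big)\,d\xi .
\]
A point $x_0\in\T^d$ and vectors $\xi_0,\xi_1,\ldots\in E^u$ determine a \emph{path} by
\[
y_n=x_n+\xi_n,\qquad x_{n+1}=Ay_n.
\]
Thus $L^tg(x_0)$ is the integral over $\xi_0,\dots,\xi_{t-1}$ of the \emph{weight}
\[
W=g(x_t)\prod_{n<t}\kappa(\xi_n)e^{\Phi(y_n)}.
\]
We measure regularity along $E^{cs}$ only, by
\[
|F|_\theta=\sup\big\{|F(x+e)-F(x)|/|e|^\theta:\ x\in\T^d,\ e\in E^{cs},\ 0<|e|\le1\big\},
\]
and we write $[g]_\theta=|\log g|_\theta$ for $g>0$. Since $A$ does not expand $E^{cs}$, we have
\begin{equation}\label{eq:growth}
[Lg]_\theta\le[g]_\theta+M.
\end{equation}
Along $E^u$ the function $\log Lg$ is $1$-Lipschitz, because $\log\kappa$ is.

\begin{lemma}[Harnack inequality]\label{lem:harnack}
Let $\eta\in(0,1]$, let $\delta>0$ be small, and put $t=\lfloor\delta^{-\eta}\rfloor$. If $g>0$ and $[g]_\theta\le\delta^{-\theta}$, then
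\[
\max L^tg\le\delta^{-\eta}\min L^tg.
\]
\end{lemma}
\begin{proof}
By (H) and Galois conjugation, $A$ has no nontrivial Jordan blocks at the roots of those irreducible factors which have a root on the unit circle. So $E^c$ is a direct sum of planes $V_i\cap E^c$, where each $V_i$ is a rational subspace on which $A$ is irreducible. Choose $0\ne e_i\in V_i\cap\Z^d$. This vector is cyclic in $V_i$, so $e_i^c\ne0$. Identify $V_i\cap E^c$ with $\CC$ so that $e_i^c=1$ and $A$ acts as multiplication by an eigenvalue $\omega_i$.

Let $D\in\T^d$, represented by a vector of bounded norm, and let $D_i\in\CC$ be the components of $D^c$. For each $i$ apply Proposition~\ref{prop:steer} to $\omega_i$ and $b=\omega_iD_i$, with $\delta^2$ and $\eta/4$ in place of $\delta$ and $\eta$. The resulting words have length at most $t/2$. Extend them by zeros to words $(k_{i,n})_{n<t}$, which adds at most $1$ to each cost. Put
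\[
k_n=\sum_ik_{i,n}e_i\in\Z^d,\qquad q_0=D^s+D^c,\qquad q_{n+1}=Aq_n+k_n^s+k_n^c .
\]
The $i$-th component of $q_n^c$ is $\omega_i^{n-1}\big(\omega_iD_i+\sum_{j<n}k_{i,j}\omega_i^{-j}\big)$. Since $A$ contracts $E^s$, we have $\sum_n|q_n^s|^\theta\le C(1+\sum_n|k_n|)$. Therefore
\begin{equation}\label{eq:cheap}
\sum_{n<t}\big(|k_n|+|q_n^s|^\theta+|q_n^c|^\alpha\big)\le C\Gamma,\qquad|q_t|\le\delta,
\end{equation}
where $\Gamma=(\log1/\delta)^\gamma$. The last inequality uses that $k_n=0$ for $n\ge t/2$.

Put $\zeta_0=-A^{-1}k_0^u-D^u$ and $\zeta_n=-A^{-1}k_n^u$ for $n\ge1$. Given a path with data $(x_0,\xi_n)$ and weight $W$, consider the two paths with data $(x_0\pm D,\xi_n\pm\zeta_n)$, and call their weights $W_\pm$. As $k_n\equiv0$ in $\T^d$, induction shows that on these paths $y_n$ is replaced by $y_n\pm(q_n-A^{-1}k_n^u)$, and $x_t$ by $x_t\pm q_t$. For $v\in\R^d$ we have
\[
\Phi(y+v)+\Phi(y-v)-2\Phi(y)\ge-M|v^c|^\alpha-2M|v^s+v^u|^\theta .
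\]
Also $\kappa(\xi+\zeta)\kappa(\xi-\zeta)\ge e^{-2|\zeta|}\kappa(\xi)^2$ and $g(x_t\pm q_t)\ge e^{-1}g(x_t)$. Hence \eqref{eq:cheap} gives $W_+W_-\ge e^{-C\Gamma}W^2$. By the Cauchy--Schwarz inequality,
\[
L^tg(x_0+D)\,L^tg(x_0-D)\ge e^{-C\Gamma}\big(L^tg(x_0)\big)^2.
\]
Now let $x_0$ be a point where $L^tg$ is maximal. Then $L^tg(x_0+D)\ge e^{-C\Gamma}L^tg(x_0)$. Here $D$ is arbitrary, and $e^{C\Gamma}\le\delta^{-\eta}$ for small $\delta$ because $\gamma<1$.
\end{proof}

\subsection{Loss of memory}

\begin{proposition}\label{prop:memory}
For every $K\ge1$ there is $n_0$ such that the following holds for $n\ge n_0$. If $g>0$ and $F$ are continuous, $[g]_\theta\le n^K$, $|F|\le1$ and $|F|_\theta\le n^K$, then
\[
\osc\frac{L^n(Fg)}{L^ng}\le n^{-K}.
\]
\end{proposition}
\begin{proof}
Replace $F$ by $F+2$, so that $1\le F\le3$. Put $\eta=\theta/(8K+12)$ and $\delta=n^{-1/(4\eta)}$. Then $\delta^{-\eta}=n^{1/4}$ and $\delta^{-\theta}=n^{2K+3}$. Let $t=\lfloor n^{1/4}\rfloor$ and
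\[
g_k=L^{kt}g,\qquad F_k=L^{kt}(Fg)/g_k,\qquad m_k=\min F_k .
\]
As $L$ is positive, the intervals $[\min,\max]$ of the functions $L^j(Fg)/L^jg$ are nested. For $kt\le n$ it follows from \eqref{eq:growth} that $[g_k]_\theta$ and $|F_k|_\theta$ are at most $Cn^K$.

Put $\eps=n^{-K-1}$ and $u=(F_k-m_k+\eps)g_k$. Then $[u]_\theta\le Cn^K/\eps\le\delta^{-\theta}$. Lemma~\ref{lem:harnack} applies to both $u$ and $g_k$. So the maximum of
\[
L^tu/L^tg_k=F_{k+1}-m_k+\eps
\]
is at most $n^{1/2}$ times its minimum. This gives $m_{k+1}-m_k+\eps\ge n^{-1/2}\osc F_{k+1}$. Since $\max F_{k+1}\le\max F_k$, we obtain
\[
(1+n^{-1/2})\osc F_{k+1}\le\osc F_k+\eps .
\]
Consequently $\osc F_k\le2(1+n^{-1/2})^{-k}+\eps n^{1/2}$. For $k=\lfloor n/t\rfloor\ge n^{3/4}/2$ and large $n$ this is at most $n^{-K}$.
\end{proof}

\begin{corollary}\label{cor:rpf}
There are $r>0$ and a continuous $H>0$ with $LH=rH$ such that:
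\begin{enumerate}[(i)]
\item $r^{-n}L^n1\to H$ uniformly;
\item $|\log H|$, $[H]_{\theta/2}$ and $\sup_n[L^n1]_{\theta/2}$ are bounded by a constant;
\item the Markov operator $\M F=L(FH)/(rH)$ has a stationary probability measure $\nu$, and $\M^nF\to\int F\,d\nu$ uniformly for every continuous $F$;
\item for fixed $0<\theta'\le\theta/2$ and $K\ge1$, and for all large $n$, we have $|\M^nF-\int F\,d\nu|\le n^{-K}$ whenever $|F|\le1$ and $|F|_{\theta'}\le n^K$.
\end{enumerate}
\end{corollary}
\begin{proof}
The functions $R_n=L^n(L1)/L^n1$ take values in nested subintervals of $[e^{-M},e^M]$. By Proposition~\ref{prop:memory} with $g=1$ and $F=e^{-M}L1$, these intervals shrink to a point $r$, and $\log(R_n/r)=O(n^{-2})$. Summing, we see that $\log(r^{-n}L^n1)$ converges to a bounded continuous function $\log H$, with error $O(1/n)$. Clearly $LH=rH$.

Given $e\in E^{cs}$ with $0<|e|\le1$, put $m=\lceil|e|^{-\theta/2}\rceil$. For $n\le m$, by \eqref{eq:growth}, the increment of $\log L^n1$ along $e$ is at most $Mm|e|^\theta\le C|e|^{\theta/2}$. For $n>m$ it differs from the increment of $\log L^m1$ by $O(1/m)$. This proves (ii).

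Finally, apply Proposition~\ref{prop:memory} with exponent $\theta'$ and $g=H$. It shows that $\M^nF$ converges to a constant for H\"older $F$, hence for continuous $F$. This constant defines $\nu$, and (iii) and (iv) follow.
\end{proof}

\subsection{The pressure}
Paths are not orbits, so $L$ must be built from a corrected potential. The correction is a variant of Sinai's reduction to one-sided potentials \cite{Sinai}. For $\ph\in C^\alpha$ and $v\in E^u$ put
\[
\Delta(x,v)=\sum_{j\ge1}\big(\ph(A^{-j}(x+v))-\ph(A^{-j}x)\big),\qquad
N(x)=\int_{E^u}\kappa(v)e^{\Delta(x,v)}\,dv .
\]
From now on $\Phi=\ph-\log N$. Given another function $\psi\in C^\alpha$, we write $\Phi_\tau$ for the function obtained in this way from $\ph+\tau\psi$.

\begin{lemma}\label{lem:Phi}
There are $\theta>0$ and $\alpha'>1$, depending only on $A$ and $\alpha$, such that $\Phi\in\F(\theta,\alpha',M)$, with $M$ bounded in terms of the $C^\alpha$ norm of $\ph$. The map $\tau\mapsto\Phi_\tau$ is $C^\infty$ with values in the space of $\theta$-H\"older functions.
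\end{lemma}
\begin{proof}
The $j$-th term of $\Delta(x,v)$ is at most $C\min(1,\lambda^{-j}|v|)$ in absolute value, so
\begin{equation}\label{eq:Delta}
|\Delta(x,v)|\le C\log(2+|v|).
\end{equation}
Moving $x$ by $e\in\R^d$ changes this term by at most
\[
C\min(\|A^{-1}\|^j|e|,\lambda^{-j}|v|)\le C(\|A^{-1}\|^j|e|)^\theta(\lambda^{-j}|v|)^{1-\theta}.
\]
For small $\theta$ the sum over $j$ is at most $C|e|^\theta(1+|v|)$.

If $e\in E^c$, then $|A^{-j}e|=|e|$. So the first and second differences of the $j$-th term along $e$ are at most $C\min(|e|,\lambda^{-j}|v|)$ and $C\min(|e|^\alpha,\lambda^{-j}|v|)$, respectively. Fix $b<1$ with $\alpha'=\alpha b>1$ and interpolate as above. The first and second differences of $\Delta(\cdot,v)$ are then at most $C|e|^b(1+|v|)$ and $C|e|^{\alpha'}(1+|v|)$.

Since $2b\ge\alpha'$, the function $e^{\Delta(\cdot,v)}$ obeys the same three estimates for $|e|\le1$, with a power of $2+|v|$ in place of $1+|v|$. These powers are integrable against $\kappa$, and $N$ is bounded above and away from $0$. Hence $N$ and $\log N$ obey the estimates too, and $\Phi\in\F$. Differentiation in $\tau$ only multiplies the integrand of $N$ by powers of the function $\Delta$ associated with $\psi$. This gives the last assertion.
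\end{proof}

Let $\Q_t$ be the finite measure $dx_0\prod_{n<t}\kappa(\xi_n)e^{\Phi(y_n)}\,d\xi_n$ on paths of length $t$. Its total mass is $\int L^t1\,dx$. To a path we attach the point
\[
z^{(t)}=A^{-t}x_t=x_0+v_t,\qquad v_t=\sum_{n<t}A^{-n}\xi_n .
\]

\begin{lemma}\label{lem:paths}
The image of $\Q_t$ under $z^{(t)}$ has a density between $C^{-1}e^{S_t\ph}$ and $Ce^{S_t\ph}$, with $C$ independent of $t$. In particular $P(\ph)=\log J+\log r$.
\end{lemma}
\begin{proof}
Put $G_t=S_t\ph(z^{(t)})+\Delta(x_0,v_t)$. Since $A^nz^{(n)}=x_n$ and $A^nz^{(n+1)}=y_n$, we have
\[
G_{n+1}-G_n=\ph(y_n)+\Delta(x_n,\xi_n)=\ph(y_n)-\Delta(y_n,-\xi_n).
\]
Use $z=z^{(t)}$ as a variable in place of $x_0$. For fixed $(\xi_n)$ this is a translation, so
\[
d\Q_t=e^{S_t\ph(z)}\,e^{\Delta(x_0,v_t)}\,dz\prod_{n<t}\frac{\kappa(\xi_n)e^{\Delta(y_n,-\xi_n)}}{N(y_n)}\,d\xi_n .
\]
The point $y_n$ is determined by $z$ and $\xi_{n+1},\dots,\xi_{t-1}$. As $\kappa$ is even, the $n$-th factor is a probability density in $\xi_n$, and by \eqref{eq:Delta} it is at most $Ce^{-|\xi_n|/2}$. So for fixed $z$ the product is a probability measure, under which each moment of $v_t$ is bounded independently of $z$ and $t$. By \eqref{eq:Delta} and Jensen's inequality, the mean of $e^{\Delta(x_0,v_t)}$ lies in $[C^{-1},C]$. The formula for $P(\ph)$ follows from \eqref{eq:pressure} and Corollary~\ref{cor:rpf}(i).
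\end{proof}

\begin{proposition}\label{prop:smooth}
For $\ph,\psi\in C^\alpha$ the function $\tau\mapsto P(\ph+\tau\psi)$ is $C^\infty$.
\end{proposition}
\begin{proof}
Let $\tau$ range over a compact interval, so that all $\Phi_\tau$ lie in one class $\F$. Let $Z_n(\tau)$ be the mass of the measure $\Q_n$ built from $\Phi_\tau$. By Lemma~\ref{lem:paths}, $n^{-1}\log Z_n(\tau)\to P(\ph+\tau\psi)-\log J$. By the Arzel\`a--Ascoli theorem it suffices to show that each derivative of $\log Z_n$ is $O(n)$, uniformly in $\tau$.

Such a derivative is a finite sum of joint cumulants, with respect to the normalized measure $\Q_n$, of sums $\sum_{i<n}G(y_i)$. Here each $G$ is a $\tau$-derivative of $\Phi_\tau$, so it is $\theta$-H\"older. By multilinearity it suffices to prove the following. If $i_1\le\dots\le i_k$ and the largest difference of consecutive indices is $m$, then the joint cumulant of $G_1(y_{i_1}),\dots,G_k(y_{i_k})$ is $O(m^{-K})$ for every $K$.

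Let the largest gap run from $a$ to $a+m$. A cumulant is a polynomial in the moments, and it vanishes if the variables split into two independent groups. So we need only show that $X$ and $Y$ have covariance $O(m^{-K})$, where $X$ is a product of some of the variables before the gap and $Y$ is a product of some of those after it. By the Markov property, the conditional expectation of $Y$ given the path up to $x_{a+1}$ is
\[
\frac{L^{m-1}(Fg)}{L^{m-1}g}(x_{a+1}),\qquad\text{where }g=L^{n-a-m}1,\quad F(x)=\E(Y\mid x_{a+m}=x).
\]
We have $[g]_{\theta/2}\le C$ by Corollary~\ref{cor:rpf}(ii). The function $F$ is bounded, and it is an integral over at most $km$ steps of the path. Moving $x$ by $e\in E^{cs}$, with the $\xi_i$ fixed, changes $Y$ by $O(|e|^\theta)$. By Corollary~\ref{cor:rpf}(ii) again, it changes the density of these steps by a factor $\exp O(m|e|^{\theta/2})$. Hence $|F|_{\theta/2}\le Cm$. By Proposition~\ref{prop:memory} the conditional expectation has oscillation $O(m^{-K})$, as required.
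\end{proof}

\subsection{The measure}
The operator $\M$ describes the Markov chain on paths in which, given $x_n=x$, the vector $\xi_n$ has density
\[
p(x,\xi)=\kappa(\xi)\,e^{\Phi(x+\xi)}\,\frac{H(A(x+\xi))}{rH(x)}.
\]
We have $C^{-1}\kappa(\xi)\le p(x,\xi)\le C\kappa(\xi)$. Moreover, for $|v|\le1$,
\begin{equation}\label{eq:kernel}
|\log p(x+v,\xi-v^u)-\log p(x,\xi)|\le C|v|^{\theta/2},
\end{equation}
and the next states in these two situations differ by $A(v^s+v^c)$. Consider the stationary chain $(x_n,\xi_n)_{n\in\Z}$ in which $x_0$ has law $\nu$, and put
\[
z_n=x_n+\sum_{j\ge0}A^{-j}\xi_{n+j}.
\]
The series converges almost surely, and $z_{n+1}=Az_n$. So the law $\mu$ of $z_0$ is $A$-invariant.

\begin{lemma}\label{lem:decay}
The measure $\mu$ is fully supported. For all $a\in(0,1]$ and $K\ge1$ there is $C$ such that, for all $a$-H\"older functions $f,g$ and all $n\ge1$,
\[
\Big|\int f\cdot g\circ A^n\,d\mu-\int f\,d\mu\int g\,d\mu\Big|\le Cn^{-K}\|f\|_{C^a}\|g\|_{C^a}.
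\]
\end{lemma}
\begin{proof}
Given $x_0=x$, finitely many $\xi_n$ can be prescribed approximately with positive probability. The remaining part of the series, from the $m$-th term on, has conditional mean size $O(\lambda^{-m})$. So the support of $\mu$ contains a translate of $E^u$, which is dense.

Let $f$ and $g$ have norm at most $1$, and put $m=\lfloor n/2\rfloor$. Truncating the series for $z_0$ and $z_n$ after $m$ terms changes $f(z_0)$ and $g(z_n)$ by $O(\lambda^{-am})$ in $L^1$. Let
\[
G_m(x)=\E\big(g(z^{(m)})\mid x_0=x\big),\qquad\theta'=\min(a,\theta/2).
\]
By \eqref{eq:kernel} we have $|G_m|_{\theta'}\le Cm$. The truncation of $z_0$ depends only on the path up to $x_m$. Given that part of the path, the conditional expectation of the truncated $g(z_n)$ is $\M^{n-m}G_m(x_m)$. This is constant up to $O(n^{-K})$ by Corollary~\ref{cor:rpf}(iv).
\end{proof}

We use three theorems of Ornstein theory \cite{Ornstein}. A finite-valued very weak Bernoulli process is Bernoulli. A system generated by an increasing sequence of Bernoulli factors is Bernoulli, possibly of infinite entropy. Factors of Bernoulli systems are Bernoulli.

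\begin{lemma}\label{lem:bernoulli}
The system $(\T^d,A,\mu)$ is Bernoulli.
\end{lemma}
\begin{proof}
We couple the chain $(x_n)$ started at an arbitrary point with a stationary chain $(x_n')$. Fix $K>4/\theta$. By Corollary~\ref{cor:rpf}(iv) and Kantorovich duality, we can arrange that $\E\|x_m-x_m'\|=O(m^{-2K})$. Then $x_m'=x_m+v$ with $|v|\le m^{-K}$, except on an event of probability $o(1)$ as $m\to\infty$.

From time $m$ to time $m^2$ try to take $\xi_m'=\xi_m-v^u$ and $\xi_n'=\xi_n$ for $n>m$. By \eqref{eq:kernel} this succeeds with probability $1-O(m^{2-K\theta/2})=1-o(1)$. In that case $\|x_n-x_n'\|\le m^{-K}$ for all $m\le n\le m^2$.

Let $\mathcal P$ be a finite partition of $\T^d$ whose boundary is $\nu$-null. Under this coupling, the expected proportion of times $n\le m^2$ at which $x_n$ and $x_n'$ lie in different elements of $\mathcal P$ tends to $0$, uniformly in the starting point. By the Markov property, the $\mathcal P$-process of the stationary chain is very weak Bernoulli. Taking a refining sequence of such partitions with diameters tending to $0$, we conclude that $(x_n)_{n\in\Z}$ is Bernoulli. As $E^u$ embeds in $\T^d$, the vector $\xi_n$ is a measurable function of $x_n$ and $x_{n+1}$. So $\mu$ is a factor of this process.
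\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $A$ satisfy \textup{(H)}. For instance, $A$ may be any ergodic toral automorphism with two-dimensional center, or any ergodic automorphism of $\T^d$ with $d\le5$. Let $1<\alpha\le2$ and $\ph\in C^\alpha$. Then:
\begin{enumerate}[(i)]
\item $\ph$ has exactly one equilibrium state $\mu$;
\item $\mu$ is fully supported and Bernoulli, and in particular has positive entropy;
\item correlations of H\"older functions with respect to $\mu$ decay faster than any power;
\item for every $\psi\in C^\alpha$ the function $\tau\mapsto P(\ph+\tau\psi)$ is $C^\infty$ on $\R$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assertion (iv) is Proposition~\ref{prop:smooth}. For $\psi\in C^\alpha$ let $P'(\psi)$ be the derivative at $\tau=0$. By \eqref{eq:tangent}, every equilibrium state gives $\psi$ the integral $P'(\psi)$. As $C^\alpha$ is dense in $C(\T^d)$, this proves (i). In view of Lemmas~\ref{lem:decay} and~\ref{lem:bernoulli}, it remains to show that the measure $\mu$ constructed above satisfies $\int\psi\,d\mu=P'(\psi)$.

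Consider the probability measures proportional to $e^{S_t\ph}dx$. By \eqref{eq:pressure}, the differentiability of the pressure and the exponential Chebyshev inequality, $S_t\psi/t\to P'(\psi)$ in probability with respect to them.

Now start the Markov chain from the Haar measure. Its law up to time $t$ is $r^{-t}H(x_t)H(x_0)^{-1}\,d\Q_t$. By Lemma~\ref{lem:paths}, the law of $z^{(t)}$ is comparable to the probability measure just considered, with a constant independent of $t$. Hence
\[
\frac1t\sum_{n<t}\E\,\psi(A^nz^{(t)})\longrightarrow P'(\psi).
\]
On the other hand, $A^nz^{(t)}=x_n+\sum_{j<t-n}A^{-j}\xi_{n+j}$. So $\E\,\psi(A^nz^{(t)})=\int\M^nG_{t-n}\,dx$, where $G_m(x)=\E(\psi(z^{(m)})\mid x_0=x)$. The continuous functions $G_m$ converge uniformly to $\E(\psi(z_0)\mid x_0=x)$. By Corollary~\ref{cor:rpf}(iii), the terms of the sum tend to $\int\psi\,d\mu$ as $n\to\infty$ and $t-n\to\infty$. Thus $\int\psi\,d\mu=P'(\psi)$.
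\end{proof}

\begin{rem}\label{rem:limits}
In Lemma~\ref{lem:fast} each step doubles the cost and multiplies $\log(1/\delta)$ by almost $1+\alpha$. If an irreducible factor has $2s$ roots on the unit circle, simultaneous Dirichlet approximation replaces this number by $1+\alpha/s$. The method therefore needs $\alpha>s$. Second differences of nonconstant smooth functions do not allow $\alpha>2$, and this is why we assume $s=1$ and $\alpha>1$. We do not know whether $-K\|x\|^\alpha$, with $\alpha\le1$ and $K$ large, can have an equilibrium state of zero entropy.
\end{rem}

\section{Summable variations do not imply uniqueness}

We now show that the conclusion of Theorem~\ref{thm:main} fails for rougher potentials, with no restriction on the center. As in Hofbauer's examples \cite{Hofbauer}, the equilibrium state freezes at a fixed point. His potentials do not have summable variations. Ours do, and the freezing comes from the arithmetic of the center. The count over doubly exponential scales below is in the spirit of Fr\"ohlich and Spencer \cite{FS}.

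Fix $\beta\in(1,2)$. Until the proof of Theorem~\ref{thm:dini} we assume that $A$ is irreducible and $E^c\ne0$. Put
\[
\ell(s)=(\log(R/s))^{-\beta},\qquad\ell(0)=0,\qquad\psi(x)=\ell(\|x\|),
\]
where $R$ is so large that $\ell$ is increasing and concave on $[0,\operatorname{diam}\T^d]$. Then $|\psi(x)-\psi(y)|\le\ell(\|x-y\|)$. We will use Liouville's inequality
\begin{equation}\label{eq:liouville}
|k^c|\ge c|k|^{-(d-1)}\qquad\text{for }0\ne k\in\Z^d.
\end{equation}
To see it, pair $k$ with a left eigenvector of $A$ which has entries in $\Z[\omega]$ and eigenvalue $\omega$ of modulus one. The result is a nonzero algebraic integer whose conjugates are $O(|k|)$, and its norm is at least $1$ in absolute value.

For $x\in\T^d$ let $\tilde x_n\in\R^d$ be a shortest lift of $A^nx$, chosen by a fixed Borel rule. The \emph{digits} $k_n=A\tilde x_n-\tilde x_{n+1}$ lie in a finite subset of $\Z^d$. There is $r_0>0$ such that $k_n=0$ whenever $\|A^nx\|<r_0$.

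If $n<n'$ are consecutive times with nonzero digits, we call $(n,n']$ a \emph{gap} of length $t=n'-n$. On a gap $|\tilde x_j^c|$ has a constant value $\delta$, so the sum of $\psi(A^jx)$ over the gap is at least $t\,\ell(\delta)$. We call the gap \emph{cheap} if $t\,\ell(\delta)<\log t$. Fix numbers $a,b$ with $1/2<a<b<1/\beta$.

\begin{lemma}\label{lem:apart}
For large $T$, any two cheap gaps of length at least $T$ are separated by at least $cT^b$ time steps.
\end{lemma}
\begin{proof}
On such a gap $(\log(R/\delta))^\beta>t/\log t$, so $\delta\le\exp(-T^b)$. Let the first gap end at $n$, let the second one be $(n',n'']$, and put $s=n'-n$. The vector
\[
k=A^{s+1}\tilde x_n-\tilde x_{n'+1}\in\Z^d
\]
satisfies $|k^c|\le2\exp(-T^b)$ and $|k|\le C\|A\|^{s+1}$. If $k\ne0$, then \eqref{eq:liouville} gives $s\ge cT^b$.

Suppose that $k=0$, and let $i<i'$ be midpoints of the two gaps. Then $\tilde x_{i'}=A^{i'-i}\tilde x_i$. Both $\tilde x_i$ and $\tilde x_{i'}$ have norm at most $C\lambda^{-T/3}+\exp(-T^b)$. The norms of the three components of $A^j\tilde x_i$ are monotone in $j$. Hence $|A^j\tilde x_i|\le|\tilde x_i|+|\tilde x_{i'}|<r_0$ for $0\le j\le i'-i$. This forces $k_n=0$, a contradiction.
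\end{proof}

\begin{proposition}\label{prop:freeze}
There is $K$ such that $h_\mu(A)\le K\int\psi\,d\mu$ for every invariant probability measure $\mu$.
\end{proposition}
\begin{proof}
We may assume that $\mu$ is ergodic. First, $h_\mu(A)$ is at most the entropy of the digit process. Indeed, fix $\eps>0$. The components $\tilde x_n^s$ and $\tilde x_n^u$ are determined to within $\eps$ by the digits in a window of fixed size around $n$. The component $\tilde x_n^c$ is determined to within $\eps$ by $k_0,\dots,k_{n-1}$ and one approximation of $\tilde x_0^c$. These data determine the name of $x$ for a partition with $\mu$-null boundary, except at a proportion of times which tends to $0$ with $\eps$.

Put $I=\int\psi\,d\mu$ and $p=\mu(k_0\ne0)$. Then $p\le I/\ell(r_0)$, and we may assume that $p>0$. Frequencies below are taken per unit of time along a typical orbit. Let $\Lambda$ be the average, per unit of time, of the sum of $\log t$ over the gaps. The entropy of a random variable $t\in\N$ is at most $2\E\log t+C$, by comparison with the distribution proportional to $t^{-2}$. So Abramov's formula gives
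\begin{equation}\label{eq:abramov}
h_\mu(A)\le Cp+2\Lambda .
\end{equation}

Let $N(T)$ be the frequency of gaps of length at least $T$, and let $E(T)$ be the frequency of those among them which are not cheap. Consider the stretches between consecutive gaps of length at least $T$. The stretches with cheap gaps at both ends have frequency at least $N(T)-2E(T)$. By Lemma~\ref{lem:apart}, each of them either contains a gap with length in $[T^a,T)$ or contains at least $cT^{b-a}$ gaps. The stretches are disjoint, so for large $T$
\[
N(T)-2E(T)\le N(T^a)-N(T)+CpT^{a-b}.
\]
Put $g=1/a<2$ and $T_j=\exp(g^j)$, and write $N_j=N(T_j)$ and $E_j=E(T_j)$. Since $T_j^a=T_{j-1}$, for all $j$ beyond some fixed $j_0$ we get
\[
N_j\le\tfrac12N_{j-1}+E_j+CpT_j^{a-b}.
\]
Multiply by $g^j$ and sum. The sums are finite because $N_j\le1/T_j$. As $g/2<1$ and $N_j\le p$, we obtain
\[
\sum_{j\ge0}g^jN_j\le Cp+C\sum_{j\ge0}g^jE_j .
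\]
A gap of length $t$ which is not cheap is counted in the last sum with weight $\sum_{g^j\le\log t}g^j\le C\log t$. This is at most $C$ times the sum of $\psi$ over that gap. Hence $\sum_jg^jE_j\le CI$. Finally, $\Lambda\le p+g\sum_jg^jN_j\le CI$, and \eqref{eq:abramov} completes the proof.
\end{proof}

\begin{theorem}\label{thm:dini}
Let $A$ be an ergodic toral automorphism which is not hyperbolic, let $1<\beta<2$, and let $m\in\N$. There is a potential $\ph$ with
\begin{equation}\label{eq:modulus}
|\ph(x)-\ph(y)|\le C\big(\log(1/\|x-y\|)\big)^{-\beta}\qquad\text{for }\|x-y\|\le1/2
\end{equation}
which has at least $m$ ergodic equilibrium states. Consequently, an ergodic toral automorphism is hyperbolic if and only if each potential with summable variations has a unique equilibrium state.
\end{theorem}
\begin{proof}
Choose an irreducible factor of the characteristic polynomial that has a root on the unit circle. There is a surjective homomorphism $\Pi_0\colon\T^d\to\T^{d'}$, with connected kernel $Y$, which intertwines $A$ with an automorphism $A'$ having this factor as its characteristic polynomial. Let $\psi$ and $K$ be as above for $A'$, and put
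\[
\Pi=2^m\Pi_0,\qquad\ph=-K\psi\circ\Pi .
\]
Then \eqref{eq:modulus} holds.

Every fiber of $\Pi$ is a finite union of cosets of $Y$, so it has topological entropy $h_0=\htop(A|_Y)$. By \cite{LW}, the entropy of an invariant measure exceeds that of its image under a factor map by at most the supremum of the topological entropies of the fibers. Together with Proposition~\ref{prop:freeze}, this gives $P(\ph)\le h_0$.

The potential vanishes on $\ker\Pi$, and $A$ permutes the connected components of this group. The Haar measure on each cycle of components is invariant and has entropy $h_0$, so it is an equilibrium state. The group of components is $(\Z/2^m\Z)^{d'}$, and $A$ preserves the order of its elements. So there are more than $m$ cycles. Each of them carries an ergodic equilibrium state, namely almost any ergodic component of its Haar measure.

Since $\beta>1$, condition \eqref{eq:modulus} implies that $\ph$ has summable variations. For hyperbolic $A$ every potential with summable variations has a unique equilibrium state, by Bowen's theorem \cite{Bowen}.
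\end{proof}

\end{document}
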